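\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\title{Reflectively cosmetic surgeries on knots of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs of slopes that are reflectively cosmetic for a
nontrivial knot in $S^3$. Either the slopes are $r$ and $-r$, or the knot is a
$(2,n)$ torus knot and the pair is one of those already known. The proof uses
Heegaard Floer theory, elementary number theory and essential laminations.
\end{abstract}

\maketitle

\section{Introduction}

Write $S^3_r(K)$ for the result of surgery with slope $r$ on a knot
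$K\subset S^3$, and $\cong$ for orientation-preserving homeomorphism. Distinct
slopes $r,r'$ are \emph{truly cosmetic} if $S^3_r(K)\cong S^3_{r'}(K)$, and
\emph{reflectively} (or chirally) \emph{cosmetic} if
$S^3_r(K)\cong-S^3_{r'}(K)$. For a nontrivial knot neither slope can be
$\infty$ \cite{GL}, and homology shows that neither can be $0$.

Two families of reflectively cosmetic pairs are classical. An amphichiral knot
has all the pairs $\{r,-r\}$. The right-handed torus knot $T_{2,n}$ has the pairs
\begin{equation}\label{torus}
\frac{2n^2m}{nm-1},\quad\frac{2n^2m}{nm+1}\qquad(m\geq1\text{ odd}),
\end{equation}
and no others; see Mathieu \cite{Mat} for $n=3$ and
\cite[Corollary A.2]{IIS1} in general. Ichihara, Ito and Saito conjectured that
this list is complete.

\begin{conj}[\cite{IIS2}]\label{conj}
Let $r,r'$ be reflectively cosmetic slopes for a nontrivial knot $K$.
\begin{enumerate}
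\item[(i)] If $r'=-r$, then $K$ is amphichiral.
\item[(ii)] If $r,r'$ have the same sign, then $K$ is a $(2,n)$ torus knot.
\item[(iii)] If $r,r'$ have opposite signs, then $r'=-r$.
\end{enumerate}
\end{conj}

Ozsv\'ath and Szab\'o \cite{OSrat} showed that cosmetic surgeries with slopes of
the same sign are $L$--spaces. Using this and Reidemeister torsion, Wang
\cite{Wang} proved that genus one knots have no truly cosmetic pairs, and that
their only possible reflectively cosmetic pairs of the same sign are Mathieu's.
The first statement was extended in \cite{NW,Han,DLM}, and a proof for all knots
has been announced in \cite{OAI}. We do not use these extensions.

Less was known about reflectively cosmetic pairs. Conjecture \ref{conj} was
verified for several families, including genus one alternating knots
\cite{IIS1}, odd alternating pretzel knots \cite{Var}, positive two-bridge knots
\cite{Ito} and hyperbolic knots with at most $15$ crossings \cite{FPS}.
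Varvarezos \cite{Var} excluded slopes of opposite signs for $L$--space knots.
Ren \cite{Ren} recently disproved (i), with asymmetric knots and slopes
$\pm1/q$. We prove the other two parts.

\begin{thm}\label{main}
Let $K\subset S^3$ be a nontrivial knot, and suppose
$S^3_r(K)\cong-S^3_{r'}(K)$ with $r\neq r'$.
\begin{enumerate}
\item If $r,r'$ have the same sign, then $K=T_{2,n}$ and $\{r,r'\}$ is one of
the pairs \eqref{torus}, up to mirroring $K$ and negating both slopes.
\item If $r,r'$ have opposite signs, then $r'=-r$.
\end{enumerate}
\end{thm}

Every pair allowed by the theorem occurs. Part (1) removes the genus hypothesis
from Wang's classification, and part (2) removes the sign hypothesis.

\begin{cor}\label{tau}
A knot with $\tau(K)\neq0$ has no reflectively cosmetic surgeries unless it is a
$(2,n)$ torus knot. This applies to all nontrivial strongly quasipositive knots
and to all alternating knots of nonzero signature.
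\end{cor}

Like Wang, we start from an equation for the torsion. We derive it from the
correction terms and study it in the group ring, where its coefficients are
$0$ and $\pm1$. For slopes of the same sign it determines the slopes and the
Alexander polynomial. An inequality for essential laminations then identifies
the knot. For slopes of opposite signs we use a descent on the order of the
first homology, controlled by Dedekind sums.

Section \ref{prelim} contains the Floer theory, Section \ref{arith} the number
theory, and Section \ref{cosm} the proof of Theorem \ref{main}.

\section{Preliminaries in Heegaard Floer theory}\label{prelim}

\subsection{Correction terms}
Let $p,q>0$ be coprime and $Y=S^3_{p/q}(K)$. Let $c$ denote the core of the
surgery and its class in $H_1(Y)$, so that $\mu=qc$ is a meridian of $K$. The
${\rm Spin}^c$ structures are labelled by $i\in\Z/p$, and adding $c$ raises $i$
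by one \cite{OSrat}. Let $d_0(i)$ be the correction terms when $K$ is the
unknot. The recursion of \cite[Proposition 4.8]{OSabs} gives
\begin{equation}\label{lens}
d_0(i+q)-d_0(i)=\frac{2i+1-p}{p}\quad(0\leq i<p),\qquad
\sum_i d_0(i)=p\,s(q,p),
\end{equation}
where $s$ is the Dedekind sum. The knot $K$ determines integers $V_j$,
$j\geq0$, which are eventually zero and satisfy $V_j-V_{j+1}\in\{0,1\}$. By
\cite[Proposition 1.6]{NW}, for $0\leq i<p$,
\begin{equation}\label{niwu}
d(Y,i)=d_0(i)-2V(i),\qquad
V(i)=\max\{V_{\lfloor i/q\rfloor},V_{\lfloor(p+q-1-i)/q\rfloor}\}.
\end{equation}

A \emph{staircase of width $N$} is a set $S\subset\Z$ with $\min S=0$ such that
$x\in S$ if and only if $N-x\notin S$. Thus $N\geq-1$ is odd and $S$ contains
all integers greater than $N$. For $b\geq1$ put
\[E(x)=1_S(x)-1_S(x-b),\qquad M=N+b.\]
Then $E$ is supported in $[0,M]$, $E(0)=1$, $E(M-x)=E(x)$, and $E$ has sum $1$
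on each residue class mod $b$. For $p>N$, let $a(x)$ be the least element of $S$
congruent to $x$ mod $p$, and let $\bar E(x)$ be the sum of $E$ over that class.
Comparing $S$ with $S+b$ in the class gives
\begin{equation}\label{apery}
a(x)-a(x-b)=b-p\bar E(x).
\end{equation}

\begin{lemma}\label{stair}
There is a staircase $S$ of width $N<p/q$ with the following property. For
either orientation of $c$ there is a map $x\colon{\rm Spin}^c(Y)\to\Z/p$ with
$x(\s+\mu)=x(\s)+1$ and
\[\tfrac p2\bigl(d(Y,\s)-d(Y,\s-c)\bigr)+\tfrac{p+N}2=a(x(\s)).\]
\end{lemma}

\begin{proof}
Let $h$ be least with $V_h=\min_iV(i)$, and put $N=2h-1$. Where the minimum is
attained, both indices in \eqref{niwu} are at least $h$, so $qN<p$. Put
$e_x=V_{x-1}-V_x$ for $1\leq x\leq h$, and $e_x=0$ for $x>h$. Consider
\[\tfrac p2\bigl(d(Y,qx)-d(Y,qx-1)\bigr)+\tfrac{p+1}2\qquad(1\leq x\leq p).\]
For the unknot this has increments $1$ by \eqref{lens} and mean $(p+1)/2$, so it
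equals $x$. Formula \eqref{niwu} adds $pe_x$ at $x$ and $-pe_x$ at $p+1-x$, for
$1\leq x\leq h$. The result is the least element congruent to $x$ of
\[S^*=\{y\geq1:e_y=0\}\cup\{1-y:e_y=1\}.\]
Take $S=S^*+h-1$. Conjugation invariance of $d$ gives the other orientation.
\end{proof}

Primes will mark the data of a second surgery.

\begin{prop}\label{equation}
Suppose $S^3_{p/q}(K)\cong\epsilon S^3_{p/q'}(K')$ with $\epsilon=\pm1$,
$p\geq3$ and $q,q'>0$. Orient the cores so that $c'=b\mu$ with $0<b<p/2$. Then
for some $y_0$,
\begin{equation}\label{eqn}
qq'b^2\equiv\epsilon\pmod p,\qquad
\bar E(x)=\bar E'(qbx+y_0)\quad\text{for all }x.
\end{equation}
\end{prop}

\begin{proof}
Write $c=b'\mu'$. Computing
$\frac p2\bigl(d(\s)-d(\s-c)-d(\s-c')+d(\s-c-c')\bigr)$ from each description
gives
\[a(x)-a(x-b)=\epsilon\bigl(a'(y)-a'(y-b')\bigr),\qquad x=x(\s),\ y=x'(\s).\]
Reducing mod $p$ gives $b'\equiv\epsilon b$. So $\mu=\epsilon qb\mu'$, and also
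$\mu'=q'b\mu$. This proves the congruence and shows that $y-\epsilon qbx$ is
constant. By \eqref{apery}, $\bar E(x)$ equals $\bar E'(y)$ if $\epsilon=1$, and
$\bar E'(y+b)=\bar E'(N'-y)$ if $\epsilon=-1$.
\end{proof}

\subsection{The reduced homology}
We work over $\Z/2$. Let $v(K)=\sum_{j\in\Z}V_{|j|}$, and let $\Theta(K)$ be
$v(K)$ plus the total dimension of the reduced parts of the groups $H_*(A_j^+)$
in the surgery formula. So $\Theta(K)=v(K)$ exactly when $K$ is an $L$--space
knot, meaning that it has a positive $L$--space surgery. By
\cite[Corollary 3.6]{NZ},
\begin{equation}\label{red}
\dim HF_{\rm red}(S^3_{p/q}(K))=q\,\Theta(K)-\sum_iV(i).
\end{equation}

Let $C=CFK^\infty(K)$. For $j\geq0$, the $j$--th term of $\Theta$ is the
dimension of the kernel of the surjection $H_*(A_j^+)\to H_*(B^+)$. In
filtration coordinates $(k,l)$, this kernel is $H_*(C\{k<0,\,l\geq j\})$. For
the mirror $\bar K$ the corresponding complex is dual to $C\{k>0,\,l\leq-j\}$,
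which becomes $C\{k<0,\,l\geq j\}$ after exchanging the coordinates and
translating. Hence $\Theta(\bar K)=\Theta(K)$. If $K$ has genus $g>0$, the term
$j=g-1$ is $\dim\widehat{HFK}(K,g)$, so $\Theta(K)>0$.

\subsection{$L$--space surgeries}
If two distinct positive surgeries on $K$ are homeomorphic, they are $L$--spaces
\cite[Theorem 9.8]{OSrat}, and both slopes are at least $2g-1$ \cite{OSrat}. A
nontrivial $L$--space knot has no cosmetic pair of opposite signs
\cite[Theorem 1.8]{Var}.

An $L$--space knot is fibred \cite{Ghi,Ni}, has $\tau=g$, and its $V_j$ are the
torsion coefficients of the symmetrized Alexander polynomial $\Delta_K$
\cite{OSlens}. So for $p/q>2g-1$ the staircase of Lemma \ref{stair} satisfies
\begin{equation}\label{alex}
N=2g-1,\qquad\sum_{x\in S}t^x=t^g\Delta_K(t)/(1-t).
\end{equation}
The next bound is in the spirit of Greene \cite{Gre}.

\begin{lemma}\label{don}
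Suppose $S^3_{p/q}(K)\cong-S^3_{p/q'}(K)$ with $p>0$, $0<q<q'$ and $g\geq2$.
Then $\ell=\lceil p/q'\rceil-2g$ satisfies $(\ell-1)(\ell-2)\geq2g$.
\end{lemma}

\begin{proof}
Continued fractions present each surgery as integral surgery on $K$ and a chain
of unknots. The two traces glue to a closed, simply connected, positive definite
four-manifold, whose form is diagonal \cite{Don}. Let $\xi$ be the class of the
handle attached to $K$ in the second trace, so $\xi^2=2g+\ell$. Since $q'>1$, it
pairs to $\pm1$ with the next class of the chain. So it has at least two nonzero
coordinates.

Delete the $0$--handle of the second trace and reverse the orientation. Then $K$
bounds a disk of class $\xi$ in a negative definite manifold, and
\cite[Theorem 1.1]{OStau} gives $2\tau(K)+\|\xi\|_1\leq2g+\ell$. Hence
$\|\xi\|_1\leq\ell$ and $2g+\ell\leq(\ell-1)^2+1$.
\end{proof}

\section{An equation in a cyclic group}\label{arith}

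In this section $p,q,q',b$ are positive integers with $b<p/2$, and $S,S'$ are
staircases of widths $N<p/q$ and $N'<p/q'$.

\begin{thm}\label{minus}
Suppose \eqref{eqn} holds with $\epsilon=-1$, $S=S'$, $q<q'$ and $N\geq3$.
Suppose $\ell=\lceil p/q'\rceil-N-1$ satisfies $(\ell-1)(\ell-2)\geq N+1$. Then
$b=2$, $E$ is supported on $\{0,M\}$, $q'=q+1$, $p=M(q+q')$, and $M$ divides
$q+q'$.
\end{thm}

Call a pair $(u,\nu)$ of positive integers \emph{admissible} if $b,u,\nu$ are
pairwise coprime and either $u=1$, or $\nu=1$, or $\{b,u,\nu\}=\{2,3,5\}$. In
the last case call it \emph{exceptional}.

\begin{thm}\label{plus}
Suppose \eqref{eqn} holds with $\epsilon=1$, $q>q'\geq6$, $b\geq2$ and
$p^2<qq'b^2$. Then there are admissible pairs $(u,\nu)$, $(u',\nu')$ and a sign
$\sigma$ with
\begin{equation}\label{line}
qbu=\nu p+\sigma u',\qquad q'bu'=\nu'p+\sigma u.
\end{equation}
\end{thm}

\subsection{Preliminaries}
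In both theorems $M,M'<p$. Let $X,X'\subset\Z$ be the supports of $E,E'$.
Equation \eqref{eqn} gives a bijection $\alpha\colon X\to X'$ with
$\alpha(x)\equiv qbx+y_0\pmod p$ and $E'\circ\alpha=E$. Its inverse has
multiplier $\epsilon q'b$. Since $E$ is symmetric, \eqref{eqn} also holds with
primed and unprimed data exchanged. Moreover
\begin{equation}\label{sym}
\alpha(M-x)=M'-\alpha(x).
\end{equation}
Indeed the two sides differ by a translation of $\Z/p$ preserving $\bar E'$,
and its order divides both $p$ and $\sum E'=b$.

\begin{lemma}\label{count}
Let $w_q(l)=\sum_{qx\equiv l\ (p)}E(x)$. If $E(x_1)=E(x_2)=1$, and $i<j$ are
congruent mod $p$ to $qx_1$ and $qx_2$, then
\[(j-i)b-p\sum_{i<l\leq j}w_q(l)=\alpha(x_2)-\alpha(x_1)\in[-M',M'].\]
\end{lemma}

\begin{proof}
By \eqref{apery} and \eqref{eqn}, the function $l\mapsto a'(bl+y_0)$ has
increments $b-pw_q(l)$. Its values at $i,j$ are $\alpha(x_1),\alpha(x_2)$,
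because these lie in $S'\cap[0,p)$.
\end{proof}

\subsection{Proof of Theorem \ref{minus}}
Put $P=p/q'$. Then $\ell\geq4$ and $P\geq N+\ell+1/q'$. If $\ell=4$ then
$N\leq5$. Composing $\alpha^2$ with the reflection shows that $X$ is preserved
by an affine map of $\Z/p$ with multiplier $q/q'$.

\head{Case 1} $b\geq N+4$.

Here $E\geq0$, and $X$ contains the $r=b-N-1\geq3$ integers of $[N+1,b-1]$.
Note that $M=2N+r+1$.

Suppose $q'\geq4$. Let $e/f$ be $q/q'$ in lowest terms, unless this is $1/2$, in
which case take $e/f=1/4$. Then $3\leq f\leq q'$ and $1/f+1/q'\leq1/2$. An
affine map with multiplier $e/f$ preserves $X$. So there are
$y_1,\dots,y_r\in[0,M]$ with all $fy_i-ei$ congruent mod $p$. The first
$h=\min(r,f)$ of these integers are distinct mod $f$. Hence
\[fM\geq(h-1)(p-e).\]
If $h=r$, then $M>(r-1)(P-1)>(r-1)(N+3)>2N+r+1$, which is false. If $h=f$, then
$M<p/2+p/q'-4$ gives
\[0\leq p\,(1/2-1/f-1/q')<e-4.\]
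So $q'\geq f>e\geq5$ and $p/6<q'$, contradicting $P>7$.

Thus $q'\leq3$. Lemma \ref{count}, with $i=q(N+1)$ and $j=q(b-1)$, gives
$(r-1)(p-qb)\leq M<p$. This excludes $q=1$. For $(q,q')=(2,3)$ put
$\kappa=p-2b$, which is odd. From $p\geq3N+13$ we get $N\leq2r+\kappa-11$, and
then $(r-1)\kappa\leq M$ gives $(r-3)(\kappa-5)\leq-6$. So $\kappa\leq3$. As
$6b^2\equiv-1$, $p$ divides $3\kappa^2+2$. Hence $p=29$ and $|X|=b=13$. But
$qb\equiv-3$ is a primitive root mod $29$, so an affine map with this multiplier
has orbits of sizes $1$ and $28$. This is a contradiction.

\head{Case 2} $b\leq N+3$ and $M>P$.

Here $\ell<b<N+\ell$ and $M<2P$. Let $Z$ be the sum of $E$ over the open
interval $I=(M-P,P)$. For $h\in\{q,q'\}$ and $l\in hI$, the only term that can
contribute to $w_h(l)$ is $E(l/h)$.

Suppose $Z\geq2$. Let $x_1<x_2$ be the extreme points of $I$ with $E=1$, and put
$Z_0=\sum_{x_1<x\leq x_2}E(x)\geq Z-1$. Lemma \ref{count} gives
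$|hb(x_2-x_1)-pZ_0|\leq M$ for both $h$. Eliminating $x_2-x_1$ gives
$(q'-q)pZ_0\leq(q+q')M$, so
\[Z-1<\frac{2M}P<\frac{4N+6}{N+\ell}.\]
The right side is less than $4$, and less than $3$ if $\ell=4$. Therefore
$Z+1\leq\ell$. This is also true if $Z<2$.

Now apply Lemma \ref{count} for $q'$, with $i=q'M-p$ and $j=p$. The sum in it is
$Z+1$, so $(2P-M)b\leq\ell P+M/q'$. Substituting $P\geq N+\ell+1/q'$ gives
\[(b-\ell)(N+\ell-b)\leq(N+\ell-b)/q',\]
contradicting $\ell<b<N+\ell$.

\head{Case 3} $M<P$.

Let $\delta_1,\dots,\delta_k$ be the successive differences of $X$. They form a
palindrome. The sets $qX$ and $q'X$ are translates in $\Z/p$, so the multisets
\[\{q\delta_1,\dots,q\delta_k,\,p-qM\},\qquad
\{q'\delta_1,\dots,q'\delta_k,\,p-q'M\}\]
agree. The number $q\min\delta_i$ can only match $p-q'M$, and $q'\max\delta_i$
can only match $p-qM$. So the minimum and the maximum each occur once, and both
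are the middle term. Hence $k=1$, $b=2$ and $p=(q+q')M$. Lemma \ref{count} gives
$|2qM-p|\leq M$, so $q'=q+1$. Finally $p$ divides $4qq'+1=(q+q')^2$, so $M$
divides $q+q'$. \qed

\subsection{Proof of Theorem \ref{plus}}
Now put $P=p/q$. Then
\[N<P<b,\qquad p\geq7N+1,\qquad p\geq6N'+1.\]
As $b>N$, we have $E\geq0$, hence $E'\geq0$. So $X$ and $X'$ are complete
residue systems mod $b$. For $0\leq x<b$, the set $X$ contains $x$ if $x\in S$,
and $x+b$ otherwise. Let $z(x)$ be the number of points of $X+P\Z$ in $(0,x]$.
Lemma \ref{count} says
\begin{equation}\label{z}
\alpha(x)-\alpha(0)=qbx-pz(x)\qquad(x\in X).
\end{equation}
In particular $z$ maps $X$ bijectively to $\Z/b$.

A \emph{run} is a maximal string of consecutive integers in $X$, and a
\emph{gap} is one in $[0,M]\setminus X$. Their sizes are their numbers of
elements. If $b\geq N+2$, there is a central run $[N+1,b-1]$ of size $r=b-N-1$.
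Each gap then has size at most $(N+1)/2$, and translation by $\pm b$ takes
distinct gaps to distinct runs. A \emph{unit step} is a number
$\alpha(x+1)-\alpha(x)$ with $x,x+1\in X$.

The main point is that \emph{the graph of $\alpha$ lies on a line}. Suppose it
does not. By \eqref{sym}, $b\geq4$, so $p\geq9$.

\head{Step 1} \emph{We have $(N,b)\neq(1,4)$ and $(N,N',b)\neq(1,1,5)$.}

In the second case $X=X'=3+\{0,\pm1,\pm3\}$. The number
$3(\alpha(4)-3)-(\alpha(6)-3)$ is a nonzero multiple of $p$ of absolute value at
most $10$, although $p>2b=10$.

In the first case $X=\{0,2,3,5\}$, $p$ is odd and $q<p$. The integers
$y_1=\alpha(3)-\alpha(2)$ and $y_5=\alpha(5)-\alpha(0)$ are odd, with distinct
absolute values at most $N'+4$. Also $5y_1-y_5$ is a nonzero multiple of $2p$.
So $p\leq3N'+11$, which leaves $(N',p,|y_1|)=(1,13,5)$ or $(3,19,7)$. Now
$4q\equiv y_1$ and $4q'y_1\equiv1$. These give $q'\equiv\pm2$, and respectively
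$q\equiv\pm2$ or $\pm3$. This contradicts $6\leq q'<q<p$.

\head{Step 2} \emph{We have $M'<p/2$.}

Otherwise $N'\geq1$ and $p/2\leq M'<2p/3$. We first note that
\begin{equation}\label{big}
p\geq2N+2N'+9,\qquad\text{and}\quad p\geq3N+2N'+8\ \text{ if }N\geq1.
\end{equation}
These follow from $p\geq\max(9,7N+1,6N'+1)$, except when $N=N'=1$ and $p\leq12$,
or $N=N'=3$ and $p=22$. Step 1 excludes the first exception. In the second,
$q'=6$ is not prime to $p$. By \eqref{big}, $r=M'-N-N'-1\geq4$.

Suppose the unit steps take two values $\kappa$ and $\kappa-p$. Both exceed
$p/3$ in absolute value, so they alternate along the central run. With
$\eta=2\kappa-p\neq0$, the $i$--th point of this run has image
$\text{const}+i\eta/2\pm(-1)^ip/4$. Thus
\[M'\geq p/2+(r-3)|\eta|/2.\]
By \eqref{big} this forces $\eta=\pm1$, so $\alpha^{-1}$ has multiplier $\pm2$.
Since $b>2N'$, successive elements of $X'$ differ by at most $(N'+3)/2$. Since
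$M+N'+3<p$, the map $\alpha^{-1}$ multiplies these differences by exactly
$\pm2$. So the graph lies on a line.

Hence all unit steps have one value $\rho$, and $(r-1)|\rho|\leq M'$. Across
some gap, $\alpha$ does not have slope $\rho$. So $N\geq1$ and
$|\rho|(N+3)/2\geq p-M'$. With $L=N+N'+2$ this gives
\[(N+3)/2\geq(1-L/M')(p-M').\]
The right side is concave in $M'$. Its values at $p/2$ and $2p/3$ are $p/2-L$
and $p/3-L/2$. By \eqref{big} both exceed $(N+3)/2$, a contradiction.

From now on, therefore, $\alpha(x_2)-\alpha(x_1)$ depends only on $x_2-x_1$.

\head{Step 3} \emph{We have $P<b-1$, and so $b\geq N+2$.}

Suppose $b-1<P<b$. For $x\in X$, the points $x\pm P$ and $x\pm b$ lie on the
same side of every element of $X$. Also $X+b\Z=\Z$. So if $M<2P$, then $z(x)=x$
on $X$, and the graph lies on a line.

Otherwise $N=b-1\geq3$ and $M=2N+1$. There are two extra points to count,
namely $M-2P\in(0,1)$ and $2P\in(M-1,M)$. So $z(M)=M+2$, and $z(x)=x+1$ at the
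other nonzero points of $X$. Put $\rho=qb-p>0$. Then \eqref{z} gives
$2p-\rho M\leq M'$. The least positive $x\in X$ is at most $(N+1)/2$, and
comparing $x$ with $M-x$ gives $\rho N\leq M'$. Hence $2p\leq10M'/3$,
contradicting Step 2.

\head{Step 4} \emph{The contradiction.}

Let $n$ be the largest size of a run and $\gamma$ the smallest size of a gap, so
$\gamma\leq n$. By Step 2, $X$ is not an arithmetic progression. So there is a
gap, and $n\geq2$ because $M\leq2b-2$. Write the unit step as $\rho=qb-\nu p$,
with $\nu\geq1$.

A gap below the central run, lying between $x$ and $x+\delta$, can be crossed
inside $X$ by one move of length $1+b$, then $\delta-2$ moves of length $1$,
then one of length $1-b$. So $\alpha(x+\delta)-\alpha(x)=\rho\delta-ep$, with
$e$ independent of the gap. By symmetry this holds for every gap, and $e\neq0$.
Thus
\begin{equation}\label{zz}
z(x)=\nu x+e\,j(x)\qquad(x\in X),
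\end{equation}
where $j(x)$ is the number of gaps below $x$. We have $(n-1)|\rho|<p/2$ and
$|(\gamma+1)\rho-ep|<p/2$. It follows that $e=\operatorname{sign}\rho$ and
$\gamma\geq n-1$. Since $b/P=\nu+\rho/p$, we obtain
\begin{equation}\label{range}
N\geq2n-3,\qquad\Bigl(\nu-\frac1{2n-2}\Bigr)N<b\leq N+n+1.
\end{equation}

If $\nu\geq3$, then \eqref{range} gives $(N,b)=(1,4)$, contrary to Step 1.

Suppose $\nu=2$. Then $z(M)$ is even. Choose $x\in X$ with
$z(x)\equiv z(M)/2\pmod b$. Then $z(M-x)\equiv z(x)$, so $M=2x$ and $b$ is odd.
Now \eqref{range} leaves
\[(n,N,b)=(2,3,5),\quad(3,3,7),\quad(3,5,9).\]
In each case there is a single gap below the central run. So $z(0)=0$, $z(1)=2$
and $z(N+1)=2N+2+e$. Moreover $e=-1$ unless $b>2N$. In each case
$z(N+1)\equiv0$ or $2\pmod b$, contradicting injectivity.

Suppose $\nu=1$. Then $\rho>0$ and $e=1$. No point of $X+P\Z$ lies strictly
between two consecutive integers of $X$. Applied to the point $P<b-1$, this
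gives $P<N+1$. Applied to $N+1-P$, it gives $1\notin S$. So $N-1\in S$,
$\gamma=1$ and $n=2$.

Let $n_i$ count the successive differences of $X$ equal to $i$. Then
$n_1+n_2+n_3=b-1$ and $n_3\leq n_1$. Differences $1$ and $2$ map to distances
$\rho$ and $p-2\rho$ in $[0,M']$. Therefore
\[b-1\leq2n_1+n_2\leq2(M'+1-\rho)+(M'+1-p+2\rho).\]
So $p\leq2b+3N'+4\leq2N+10+(p-1)/2$. With $p\geq7N+1$ this gives $N\leq5$. Also
$z(N+1)>z(P)=b$, so $j(N+1)\geq b-N\geq2$. Only two sets remain:
\[X=\{0,2,4,6,7,9,11,13\}\ \ (b=8),\qquad X=\{0,3,4,6,8,9,12\}\ \ (b=7).\]
By \eqref{zz}, $z(11)\equiv z(0)\pmod8$ in the first, and
$z(8)\equiv z(3)\pmod7$ in the second. This contradiction shows that the graph
of $\alpha$ lies on a line.

\medskip
Let $(u,\sigma u')$, with $u,u'>0$, be a primitive vector of the lattice
$\{(x,y):y\equiv qbx\bmod p\}$ parallel to this line. Then \eqref{line} holds
for some integers $\nu,\nu'$, and primitivity gives
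$\gcd(u,\nu)=\gcd(u',\nu')=1$. All differences in $X$ are multiples of $u$. So
$\gcd(u,b)=1$ and $M\geq(b-1)u$, and likewise for $u'$. By \eqref{line}, $\nu$
and $\nu'$ are prime to $b$ as well.

Since $N<b$ and $N'<b\sqrt{q/q'}$, we get $u\leq3<q'$ and
$u'<2+2\sqrt{q/q'}<q$. Hence $\nu\geq1$ and
\[\nu(bu-b-u)\leq\nu N<\nu p/q<bu+1.\]
So $1/b+1/u+1/\nu\geq1$, and $(u,\nu)$ is admissible. The same argument applies
to $(u',\nu')$. \qed

\subsection{Dedekind sums}
Fix $q>q'$. For $p$ prime to $qq'$ put
\[D(p)=12\bigl(s(q,p)-s(q',p)\bigr),\qquad
R(p)=\frac{12\bigl(s(p,q')-s(p,q)\bigr)}{q-q'}.\]
The reciprocity law gives
\begin{equation}\label{recip}
\frac{D(p)}{q-q'}=R(p)-\frac p{qq'}+\frac{qq'-1}{pqq'}.
\end{equation}
Now $R(p)$ depends only on $p$ mod $qq'$, and changes sign under
$p\mapsto-p^{-1}$. Hence
\begin{align}
D(p)&<D(n)-(q-q')&&\text{if $p>n$ and $p\equiv n \bmod qq'$},\label{mono}\\
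D(p)+D(m)&\leq0&&\text{if $pm=qq'b^2-1$}.\label{flip}
\end{align}
If $pm=qq'b^2-1$, then \eqref{line} implies
\begin{equation}\label{dual}
qb\nu'=u'm-\sigma\nu,\qquad q'b\nu=um-\sigma\nu'.
\end{equation}
This is \eqref{line} for $m$, with pairs $(\nu',u')$, $(\nu,u)$ and sign
$-\sigma$.

\begin{prop}\label{ded}
Suppose $q>q'\geq6$, $b\geq2$, $qq'b^2\equiv1\pmod p$, and \eqref{line} holds
with admissible pairs. Then $D(p)\leq(q-q')\min(1,24/p)$.
\end{prop}

\begin{proof}
We use the three-term relation of Rademacher and Dieter \cite[Lemma 1]{Gir}. It
says that if $qk-hp=\sigma w$ with $k,w>0$, and $hh^*-tk=1$, then
\[12s(q,p)=12s(h,k)+12\sigma s(tp-h^*q,w)
+\sigma\Bigl(\frac{p^2+k^2+w^2}{pkw}-3\Bigr).\]
Take $(h,k,w)=(\nu,bu,u')$. By \eqref{line} and \eqref{dual},
$b\nu'(tp-h^*q)\equiv\sigma\pmod{u'}$, so the middle term is $12s(b\nu',u')$.
Subtract the analogous formula for $q'$. Since \eqref{line} gives
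$u\nu\equiv u'\nu'\pmod b$, the result is
\[D(p)=G(u,\nu)-G(u',\nu')+\sigma\frac{(b^2-1)(u^2-u'^2)}{pbuu'},\]
where $G(u,\nu)=12\bigl(s(\nu,bu)-s(b\nu,u)-s(u\nu,b)\bigr)$.

Put $A(u)=(b^2-1)(u^2-1)/24$. Let $\lambda=1$ if $(u,\nu)$ is exceptional, and
$\lambda=0$ otherwise. Then $G(u,\nu)=24(\nu A(u)/(bu)-\lambda)$. This is clear
for $u=1$ and is reciprocity for $\nu=1$. For exceptional pairs with $\nu=5,3,2$,
both sides equal $-4,-12/5,8/5$. Using \eqref{line}, we obtain
\[pD(p)/24=\omega-\omega',\qquad\omega=qA(u)-\lambda p,\quad
\omega'=q'A(u')-\lambda'p.\]
For an exceptional pair we have $u\nu\equiv1\pmod b$, and
\[\omega=(\sigma u'-q)/\nu\quad(\nu=3,5),\qquad
\omega=(\sigma u'+q)/2\quad(\nu=2).\]

We claim that $u/\nu<u'/\nu'$. Eliminating $p$ from \eqref{line} gives
\begin{equation}\label{elim}
b(qu\nu'-q'u'\nu)=\sigma(u'\nu'-u\nu).
\end{equation}
If $u\nu'\geq u'\nu$, the left side is at least $bu\nu'$. So either $u'>bu$, and
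then $\nu'>b\nu$, or $\nu>b\nu'$, and then $u>bu'$. Admissibility forces $b=2$
and $(u,\nu,u',\nu')=(1,1,3,5)$ or $(5,3,1,1)$. Then $10q-6q'=\pm14$, which is
impossible. This proves the claim. There are now four cases.

\head{Case 1} $\nu=1<u$. If $\lambda'=1$, then $u\equiv1\pmod b$, so
$u\geq3>u'/\nu'$. Hence $\nu'=1$ and $u'>u$. Then $\omega-\omega'$ is a positive
multiple of $(u-u')\bigl(p(uu'+1)+\sigma(u+u')\bigr)\leq0$.

\head{Case 2} $\lambda=1$ and $\nu=2$. The claim forces $\nu'=1$ and
$u'\geq b+1\geq4$. By \eqref{elim}, $q<q'u'$. So
$\omega<q'u'<q'(u'^2-1)/3\leq\omega'$.

\head{Case 3} $\lambda=1$ and $\nu\in\{3,5\}$. If $\lambda'=0$, then
$\omega<u'-1\leq\omega'$. If $\lambda'=1$, then $(u',\nu')=(\nu,u)$ with
$u<\nu$, and $qu^2=q'\nu^2$ by \eqref{elim}. So
$\omega=\sigma-q/\nu<\sigma-q'/u\leq\omega'$.

\head{Case 4} $u=1$. Here $\omega=0$, so $D(p)>0$ only if $\lambda'=1$ and
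$\nu'\in\{3,5\}$. Put $w=-\omega'$. This is a positive integer,
$q'=\nu'w+\sigma$, and $D(p)=24w/p$. We have $\nu\equiv1\pmod b$ and
$\nu>\nu'/u'$, so \eqref{line} gives the following table.
\[\begin{array}{c|cccc}
(b,u',\nu')&(2,3,5)&(3,2,5)&(2,5,3)&(5,2,3)\\\hline
p&6w+\sigma&6w+\sigma&10w+3\sigma&10w+3\sigma\\
\nu\geq&3&4&1&6\\
q-q'\geq&4w+2\sigma&3w+\sigma&2w+3\sigma&9w+3\sigma
\end{array}\]
When $\sigma=-1$, the bound $q'\geq6$ gives $w\geq2$ in the first two columns
and $w\geq3$ in the last two. In every column, $q-q'$ is therefore at least $w$
and at least $24w/p$.
\end{proof}

\section{Cosmetic surgeries on knots of any genus}\label{cosm}

\subsection{An inequality for essential laminations}
The next proposition is proved by a counting argument of the kind used for
quasimorphisms and stable commutator length \cite{Cal}. Related questions on
small rational genus are studied in \cite{CG}.

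\begin{prop}\label{lam}
Let $Y$ be a closed oriented three-manifold with an essential lamination.
Suppose a complementary region $V$ is an ideal $k$--gon bundle over the circle,
with $k\geq3$ and core $c$. Let $F$ be an oriented surface of genus $g\geq1$
with one boundary component, mapped to $Y$ so that $\partial F$ runs $p$ times
around a loop $\gamma\subset Y\setminus c$. If $p>3(4g-1)$ and $\gamma$ is not
freely homotopic to a power of $c$, then
\[(k-2)\operatorname{dist}\bigl(F\cdot c,\tfrac p2\Z\bigr)\leq4g-1.\]
\end{prop}

\begin{proof}
By \cite{GO}, the universal cover $\tilde Y$ is $\R^3$, the lifted leaves are
properly embedded planes, and a small product chart meets each leaf in at most
one plaque. Call the lifts of $V$ \emph{pillars}. The complement of a pillar has
$k$ cyclically ordered components, its \emph{sides}. Three points lie in three
different sides of at most one pillar, because a second pillar lies in a single
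side of the first. Regard $\gamma$ as a deck transformation. It preserves no
pillar.

\emph{There is a point $x_0$, outside all pillars, whose $\gamma$--orbit meets
at most two sides of each pillar.} If $\gamma$ preserves a leaf, take $x_0$ on
it. If a leaf bounds an open half-space $H$ with $\gamma H\subset H$, take
$x_0\in\partial H$. A pillar lies inside or outside each of the nested sets
$\gamma^iH$. The points $\gamma^ix_0$ for which it lies inside are all in one
side, and so are the others.

Otherwise every leaf bounds an open half-space $H$ with
$H\cap\gamma H=\emptyset$. Call such half-spaces small. Two small half-spaces
cannot cover $\tilde Y$, since $\gamma$ would move a common point out of both.
So any two are nested or disjoint. If they all together covered $\tilde Y$, a
path from a point $x$ to $\gamma x$ would lie in one of them, which is
impossible. Choose $x_0$ in none of them; its orbit then avoids them too. Every
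pillar $W$ lies in a small half-space, since some leaf separates $W$ from
$\gamma W$. So the orbit lies in one side of $W$. This proves the assertion.

For each pillar $W$, map the complement of its core to $\R/k\Z$. Send the
$i$--th side to $i$, and the cusp between sides $i$ and $i+1$ into $(i,i+1)$,
with degree one on the meridian. Let $\beta$ be a path that avoids the cores and
has its ends outside the pillars. Let $\theta_W(\beta)\in\Z$ be the total change
of this map along $\beta$.

Only finitely many $W$ have $|\theta_W(\beta)|\geq2$. Indeed, for such $W$ the
path leaves the cusps while in $W$, or meets three sides of $W$. The first
happens for finitely many $W$ by compactness. For the second, cover $\beta$ by
finitely many product charts and mark a point on the top and on the bottom of
each. Every side meeting $\beta$ contains a marked point, and each triple of
marked points accounts for at most one $W$.

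For an odd $k$--periodic function $\psi\colon\Z\to\R$ we can therefore define
\[\phi_\psi(\beta)=\sum_W\bigl(\psi(\theta_W(\beta))-\psi(1)\theta_W(\beta)\bigr).\]
This is invariant under deck transformations and changes sign when $\beta$ is
reversed. Put $\|\psi\|=\max|\psi(i)+\psi(j)-\psi(i+j)|$.

Base $\gamma$ at the image of $x_0$. This changes $F\cdot c$ by a multiple of
$p$. Cut $F$ into a $(4g+p)$--gon and lift it. Divide it into $4g-1$ triangles
and a further $p-1$ triangles with vertices among $x_0,\dots,\gamma^px_0$. After
a homotopy, all vertices are lifts of the base point and all edges miss the
cores.

For each triangle and each $W$, the three values of $\theta_W$ add up to $k$
times the intersection number of the triangle with the core of $W$. The three
values of $\psi\circ\theta_W$ add up to zero, unless the vertices lie in three
different sides. That happens for at most one $W$, and never for the last $p-1$
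triangles. Summing over the triangles, the interior edges cancel, and
\begin{equation}\label{qm}
|p\,\phi_\psi(\gamma)+k\,\psi(1)\,F\cdot c|\leq(4g-1)\|\psi\|.
\end{equation}

For $2\leq j<k/2$, let $\psi$ be $\pm1$ on $\pm j+k\Z$ and zero elsewhere. Then
$\|\psi\|\leq3$ and $\phi_\psi(\gamma)$ is an integer, so it vanishes by
\eqref{qm}. By linearity, $\phi_\psi(\gamma)=\psi(1)\phi_{\psi_0}(\gamma)$ for
every $\psi$, where $\psi_0(j)=j$ for $|j|<k/2$. Since
$\psi_0(j)-j\in\frac k2\Z$ for all $j$, we have
$\phi_{\psi_0}(\gamma)\in\frac k2\Z$. Finally take $\psi(j)=1-2j/k$ for $0<j<k$.
Then $\|\psi\|=1$ and $k\psi(1)=k-2$, and \eqref{qm} gives the result.
\end{proof}

\subsection{Slopes of the same sign}

\begin{proof}[Proof of Theorem \ref{main}(1)]
After mirroring, $Y=S^3_{p/q}(K)\cong-S^3_{p/q'}(K)$ with $p>0$ and $0<q<q'$.
Then $K$ is an $L$--space knot and $p/q'>2g-1$. If $g=1$, then $K$ is the
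right-handed trefoil \cite{Ghi} and the slopes are known \cite{Wang,IIS1}.

Let $g\geq2$ and $n=2g+1$. Proposition \ref{equation}, Lemma \ref{don} and
Theorem \ref{minus}, with \eqref{alex}, give
\[t^g\Delta_K(t)=\frac{1+t^n}{1+t},\qquad p=n^2m,\qquad
q=\frac{nm-1}2,\quad q'=\frac{nm+1}2\]
for some odd $m$. They also give $c'=\pm2\mu$ and $c=\pm2\mu'$. These are the
slopes \eqref{torus}. The only positive torus knot with this polynomial is
$T_{2,n}$. It remains to exclude satellite knots and hyperbolic knots.

\head{Satellite knots.}
Let $\sigma_K$ be the Levine--Tristram signature. The total Casson--Gordon
invariant changes sign with the orientation. For $S^3_{p/q}(K)$ it equals its
value for the unknot minus $\sum_{\zeta^p=1}\sigma_K(\zeta)$ \cite{BL}. Our
slopes are reflectively cosmetic for both $K$ and $T_{2,n}$, so this sum is the
same for the two knots.

The roots of $\Delta_K$ are simple, so $\sigma_K$ jumps by $\pm2$ at each. Along
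the upper half circle every jump of $\sigma_{T_{2,n}}$ is $-2$. Hence
$\sigma_K\geq\sigma_{T_{2,n}}$ away from the roots, and equality must hold at
all $p$--th roots of unity. These separate the roots of $\Delta_K$. So every
jump of $\sigma_K$ along the upper half circle is $-2$.

Suppose $K$ has companion $J$ and pattern knot $Q$, with winding number $w$. As
$K$ is an $L$--space knot, $J$ is fibred and $w\geq2$ (\cite[Section 7]{BM},
with \cite{HRW}). We have $\Delta_K(t)=\Delta_Q(t)\Delta_J(t^w)$ and
$\sigma_K(\zeta)=\sigma_Q(\zeta)+\sigma_J(\zeta^w)$ \cite{Lit}. So $\Delta_J$
has a root $e^{i\theta}$ with $0<\theta<\pi$. The points $e^{i\theta/w}$ and
$e^{i(2\pi-\theta)/w}$ of the upper half circle are roots of $\Delta_K$ but not
of $\Delta_Q$. The jumps of $\sigma_K$ at them are opposite, a contradiction.

\head{Hyperbolic knots.}
The two slopes have distance $p>8$, so $Y$ is hyperbolic \cite{LM}. Also
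$c'=\pm2qc\neq\pm c$ in homology. Of the two cores, let $\gamma$ be the one with
the shorter geodesic representative (either, in case of a tie), and let $c_0$ be
the other. Then $\gamma$ is not freely homotopic to a power of $c_0$. Let $p/h$
be the slope whose core is $c_0$.

Suspend the stable lamination of the monodromy of $K$. Its degeneracy locus
consists of $d$ meridians plus $e$ longitudes, where $d$ is the number of
boundary prongs. The Euler--Poincar\'e formula gives $d\leq4g-2$. Since $K$
supports the tight contact structure \cite{Hed}, its fractional Dehn twist
coefficient is nonzero \cite{HKM}, so $e\neq0$. Therefore
\[k=|pe-hd|\geq n^2m-(nm+1)(n-2)=2nm-n+2\geq n+2.\]
By \cite[Theorem 5.3]{GO} the lamination remains essential in $Y$, and $c_0$ is
the core of an ideal $k$--gon bundle.

Let $F$ be the fibre surface from the other surgery description. Its boundary
runs $p$ times around $\gamma$, and $F\cdot c_0\equiv\pm2\pmod p$. Also
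$p\geq n^2>6n-9=3(4g-1)$. Proposition \ref{lam} gives
$2n\leq2(k-2)\leq2n-3$, which is absurd.
\end{proof}

\subsection{Slopes of opposite signs}
Fix $q>q'>0$. Call $(p,b)$ \emph{realizable} if there are knots $K_1,K_2$ and a
homeomorphism $S^3_{p/q}(K_1)\cong S^3_{p/q'}(K_2)$ under which $c'=\pm b\mu$.
The next lemma adapts the familiar way of getting two surgery descriptions from
a two-component link \cite{Bra}.

\begin{lemma}\label{descent}
If $(p,b)$ is realizable with $p\geq3$ and $b>0$, then so is $(m,b)$, where
$m=(qq'b^2-1)/p$.
\end{lemma}

\begin{proof}
Passing $c'$ through $c$ changes its linking number with $K_1$ by $\pm p$. So we
may take $c,c'$ disjoint with $|{\rm lk}(K_1,c')|=b$. Then
$|{\rm lk}(K_2,c)|=b$ too, because both numbers equal $p\,|{\rm lk}(c,c')|$.

The curve $\mu'$ has some slope $m_1/q'$ on $c'$, viewed in the sphere
containing $K_1$. Surgery on $K_1\cup c'$ with slopes $p/q$ and $m_1/q'$ gives
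the sphere containing $K_2$. Hence $pm_1-qq'b^2=\pm1$. As
$qq'b^2\equiv1\pmod p$ and $p\geq3$, we get $m_1=m$.

Filling the exterior of $c\cup c'$ along $\mu$ and $\mu'$ therefore gives
$S^3_{m/q'}(c')$. By symmetry it also gives $S^3_{m/q}(c)$. The core of the
first description is $K_2$, which links $c$ exactly $\pm b$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose $r'\neq-r$. After exchanging $K$ with $\bar K$ if necessary, we have
$S^3_{p/q}(K)\cong S^3_{p/q'}(\bar K)$ with $p>0$ and $q>q'>0$. Let $\Sigma$ and
$\Sigma'$ be the sums $\sum_iV(i)$ for the two surgeries. Put
$\Theta=\Theta(K)=\Theta(\bar K)$. Equations \eqref{red}, \eqref{lens} and
\eqref{niwu} give
\begin{equation}\label{theta}
(q-q')\Theta=\Sigma-\Sigma'=pD(p)/24.
\end{equation}
So $D(p)>0$ and $v(K)\geq1$. By Varvarezos's theorem $K$ is not an $L$--space
knot, so $\Theta>v(K)$. Since $\Sigma\leq qv(K)\leq q(\Theta-1)$, we conclude
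that
\[\Theta\geq2,\qquad\Theta\geq q/q'.\]

\head{Case 1} $q'\geq6$.

We construct realizable pairs $(p_i,b_i)$ with $p_0=p$ and $(-1)^iD(p_i)>0$.
Since $D(p_i)\neq0$, we have $p_i\geq3$ and may normalize $0<b_i<p_i/2$. Also
$b_i\geq2$, because $qq'\equiv1\pmod{p_i}$ would give $D(p_i)=0$. Put
\[p_{i+1}=(qq'b_i^2-1)/p_i,\qquad b_{i+1}\equiv\pm b_i\pmod{p_{i+1}},\]
which is realizable by Lemma \ref{descent}. Then $b_{i+1}\leq b_i$. So
$p_{i+2}\leq p_i$, and these two numbers are congruent mod $qq'$. By
\eqref{mono} and \eqref{flip} the signs of $D(p_i)$ continue to alternate, so
the construction never stops.

Choose $l$ with $p_{l+1}\geq p_l$. Then $p_l^2<qq'b_l^2$. By Theorem \ref{plus}
and \eqref{dual}, Proposition \ref{ded} applies to both $p_l$ and $p_{l+1}$. Let
$n$ be the one with even index. If $n=p$, the proposition and \eqref{theta} give
$\Theta\leq1$. If $n<p$, the proposition and \eqref{mono} give $D(p)<0$. Both
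are contradictions.

\head{Case 2} $q'\leq5$.

Put $R=R(p)$. By \eqref{recip} and \eqref{theta},
\begin{equation}\label{quad}
24\Theta=1+pR-\frac{p^2+1}{qq'}<1+\frac{qq'R^2}4.
\end{equation}
So $R>0$, and $\Theta\geq q/q'$ gives $(q'R)^2>92$. The bound
$|12s(p,h)|\leq(h-1)(h-2)/h$ gives
\[R\leq1+\frac{2q'-6+2/q+2/q'}{q-q'}.\]
Only the following pairs survive.
\[\begin{array}{c|ccccccc}
(q,q')&(5,4)&(6,4)&(6,5)&(7,5)&(8,5)&(9,5)&(10,5)\\\hline
qq'R^2<&305&141&987&392&261&210&185
\end{array}\]
Since $\Theta\geq2$, \eqref{quad} excludes $(6,4)$ and $(10,5)$.

Suppose $\Theta\leq3$. The value $v(K)=2$ is impossible because
$V_0\leq V_1+1$. So $v(K)=1$ and $\Sigma=\min(p,q)$. If $\Sigma'>0$, then
$\Sigma'\geq\min(p,q')$, and \eqref{theta} gives $\Theta\leq1$. So
$(q-q')\Theta=\min(p,q)$. For none of the five remaining pairs is $q/(q-q')$
equal to $2$ or $3$. Hence $p<q\leq9$ and $D(p)=24$, contradicting $|D(p)|<2p$.

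Thus $\Theta\geq4$ and $qq'R^2>380$. So $q'=5$ and $q\in\{6,7\}$. The values of
$12s(p,h)$ are $0,\pm\frac{12}5$ for $h=5$, $\pm\frac{10}3$ for $h=6$, and
$\pm\frac67,\pm\frac{30}7$ for $h=7$. So $R$ must take its largest value, which
means $p\equiv1\pmod5$ and $p\equiv-1\pmod q$. For $q=7$, \eqref{quad} then
gives $24\Theta\leq90$, which is too small. For $q=6$ it gives
\[24\Theta=1+\frac{p(172-p)-1}{30},\qquad p\equiv11\pmod{30}.\]
The positive values are $60$, $180$ and $240$. As $\Theta$ is an integer, $p=71$
or $p=101$. The congruence $30b^2\equiv1$ gives $b=20$ or $b=8$ respectively. We
use the notation of Section \ref{arith}.

For $(p,b)=(71,20)$ we have $N\leq11$ and $M'\leq33$. So $X$ contains
$12,13,14$. But $qb\equiv-22$, so their images cannot all lie in $[0,33]$.

For $(101,8)$, Lemma \ref{descent} shows that $(19,8)$ is realizable. For that
pair $N,N'\leq3$ and $M\leq11$. Successive elements of $X'$ differ by at most
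$3$, and $q'b\equiv2\pmod{19}$. So $\alpha^{-1}$ exactly doubles these
differences, and $M=2M'\geq14$. This last contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tau}]
By Theorem \ref{main} we need only exclude the pairs $\pm p/q$. The rank of
$\widehat{HF}(S^3_{p/q}(K))$ is $|p-q(2\tau-\varepsilon)|+|q|C$, where
$\varepsilon\in\{0,\pm1\}$ and $C$ depend only on $K$ \cite[Section 2]{Var}. The
ranks for $\pm q$ agree only if $2\tau=\varepsilon$, which forces $\tau=0$.
\end{proof}

\noindent\textbf{Remark.} Theorem \ref{main} classifies the pairs of slopes. It
does not classify the knots that admit a pair $\{r,-r\}$. By Ren's examples
these include asymmetric knots as well as amphichiral ones.

\begin{thebibliography}{99}
\bibitem{BM} K Baker, K Motegi, \emph{Seifert vs.\ slice genera of knots in
twist families and a braid axis conjecture}, Proc. London Math. Soc. 119 (2019);
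arXiv:1705.10373.
\bibitem{BL} S Boyer, D Lines, \emph{Surgery formulae for Casson's invariant and
extensions to homology lens spaces}, J. Reine Angew. Math. 405 (1990).
\bibitem{Bra} W Brakes, \emph{Manifolds with multiple knot-surgery
descriptions}, Math. Proc. Cambridge Philos. Soc. 87 (1980).
\bibitem{Cal} D Calegari, \emph{scl}, MSJ Memoirs 20 (2009).
\bibitem{CG} D Calegari, C Gordon, \emph{Knots with small rational genus},
Comment. Math. Helv. 88 (2013).
\bibitem{DLM} A Daemi, T Lidman, M Miller Eismeier, \emph{Filtered instanton
homology and cosmetic surgery}, arXiv:2410.21248.
\bibitem{Don} S Donaldson, \emph{An application of gauge theory to
four-dimensional topology}, J. Differential Geom. 18 (1983).
\bibitem{FPS} D Futer, J Purcell, S Schleimer, \emph{Excluding cosmetic
surgeries on hyperbolic 3--manifolds}, J. Comput. Geom. (2025).
\bibitem{GO} D Gabai, U Oertel, \emph{Essential laminations in 3--manifolds},
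Ann. of Math. 130 (1989).
\bibitem{Ghi} P Ghiggini, \emph{Knot Floer homology detects genus-one fibred
knots}, Amer. J. Math. 130 (2008).
\bibitem{Gir} K Girstmair, \emph{Dedekind sums with predictable signs}, Acta
Arith. 83 (1998).
\bibitem{GL} C Gordon, J Luecke, \emph{Knots are determined by their
complements}, J. Amer. Math. Soc. 2 (1989).
\bibitem{Gre} J Greene, \emph{L-space surgeries, genus bounds, and the cabling
conjecture}, J. Differential Geom. 100 (2015).
\bibitem{Han} J Hanselman, \emph{Heegaard Floer homology and cosmetic surgeries
in $S^3$}, J. Eur. Math. Soc. 25 (2023).
\bibitem{HRW} J Hanselman, J Rasmussen, L Watson, \emph{Bordered Floer homology
for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37
(2024).
\bibitem{Hed} M Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o
concordance invariant}, J. Knot Theory Ramifications 19 (2010).
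\bibitem{HKM} K Honda, W Kazez, G Mati\'c, \emph{Right-veering diffeomorphisms
of compact surfaces with boundary}, Invent. Math. 169 (2007).
\bibitem{IIS1} K Ichihara, T Ito, T Saito, \emph{Chirally cosmetic surgeries and
Casson invariants}, Tokyo J. Math. 44 (2021).
\bibitem{IIS2} K Ichihara, T Ito, T Saito, \emph{On constraints for knots to
admit chirally cosmetic surgeries and their calculations}, arXiv:2112.04156.
\bibitem{Ito} T Ito, \emph{A non-torus positive 2--bridge knot does not admit
chirally cosmetic surgeries}, arXiv:2311.02829.
\bibitem{LM} M Lackenby, R Meyerhoff, \emph{The maximal number of exceptional
Dehn surgeries}, Invent. Math. 191 (2013).
\bibitem{Lit} R Litherland, \emph{Signatures of iterated torus knots}, Lecture
Notes in Math. 722, Springer (1979).
\bibitem{Mat} Y Mathieu, \emph{Closed 3--manifolds unchanged by Dehn surgery},
J. Knot Theory Ramifications 1 (1992).
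\bibitem{Ni} Y Ni, \emph{Knot Floer homology detects fibred knots}, Invent.
Math. 170 (2007).
\bibitem{NW} Y Ni, Z Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine
Angew. Math. 706 (2015).
\bibitem{NZ} Y Ni, X Zhang, \emph{Characterizing slopes for torus knots},
Algebr. Geom. Topol. 14 (2014).
\bibitem{OAI} OpenAI, \emph{Purely cosmetic surgery on knots in the
three-sphere}, preprint (2026), github.com/openai/math.
\bibitem{OSabs} P Ozsv\'ath, Z Szab\'o, \emph{Absolutely graded Floer homologies
and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).
\bibitem{OStau} P Ozsv\'ath, Z Szab\'o, \emph{Knot Floer homology and the
four-ball genus}, Geom. Topol. 7 (2003).
\bibitem{OSlens} P Ozsv\'ath, Z Szab\'o, \emph{On knot Floer homology and lens
space surgeries}, Topology 44 (2005).
\bibitem{OSrat} P Ozsv\'ath, Z Szab\'o, \emph{Knot Floer homology and rational
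surgeries}, Algebr. Geom. Topol. 11 (2011).
\bibitem{Ren} Q Ren, \emph{Families of cosmetic surgeries}, arXiv:2604.02672.
\bibitem{Var} K Varvarezos, \emph{Heegaard Floer homology and chirally cosmetic
surgeries}, arXiv:2112.03144.
\bibitem{Wang} J Wang, \emph{Cosmetic surgeries on genus one knots}, Algebr.
Geom. Topol. 6 (2006) 1491--1517.
\end{thebibliography}

\end{document}
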